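\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbf R}
\newcommand\cF{\mathcal F}
\newcommand\cS{\mathcal S}
\newcommand\cN{\mathcal N}
\newcommand\cH{\mathcal H}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Rough subconformal waves in $\R^{1+3}$]{Global wellposedness at the Lindblad--Sogge regularity for subconformal wave equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lindblad and Sogge showed that the defocusing wave equation $\Box u=|u|^{p-1}u$ in $\R^{1+3}$ with $2<p<3$ is locally wellposed in $H^s\times H^{s-1}$ for $s\ge s_p:=\frac{p-2}{p-1}$. Kenig, Ponce, and Vega obtained global solutions above a larger threshold. We close this gap for $2<p<\frac52$: all data of regularity $s_p$ give global solutions, with no restriction on size or symmetry. For $\frac52\le p<3$ we obtain global wellposedness when $s>s_p+\frac{2p-5}{4p}$. The main tool is a weighted $L^2$ estimate for waves in which the weight is controlled only through its flux across light cones.
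\end{abstract}

\maketitle

\section{Introduction}

We study rough real-valued solutions of the defocusing wave equation
\begin{equation}\label{nlw}
\Box u=f(u),\qquad f(u):=|u|^{p-1}u,
\end{equation}
in three spatial dimensions, where $\Box:=-\partial_t^2+\Delta$ and the power is subconformal, $2<p<3$. Write $u[t]:=(u(t),\partial_tu(t))$ and $\cH^s:=H^s(\R^3)\times H^{s-1}(\R^3)$. The energy
$$E(u[t]):=\int_{\R^3}\frac12|\nabla_{t,x}u|^2+\frac1{p+1}|u|^{p+1}\,dx$$
is conserved, and data in $\cH^1$ give global solutions; this goes back to J\"orgens \cite{jorgens}. The local theory needs much less. Lindblad and Sogge \cite{ls} proved local wellposedness for
$$s\ge s_p:=\frac{p-2}{p-1},$$
and showed that for the focusing sign this cannot be improved. The exponent $s_p$ is larger than the scaling exponent $\frac32-\frac2{p-1}$. It is dictated by waves that concentrate along a light ray.

It is natural to expect all these local solutions to be global, although their energy is infinite. Using the Fourier truncation method of Bourgain \cite{bourgain}, Kenig, Ponce, and Vega \cite{kpv} obtained global solutions for
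$$\frac{26p-3p^2-39}{2(p-1)(7-p)}<s<1;$$
see also \cite{mz}. This threshold exceeds $s_p$ throughout $2<p<3$. Much of the later work concerns $p\ge3$: see \cite{gp}, \cite{bc}, \cite{roy} for the cubic equation above the critical regularity, and \cite{dodson1}, \cite{dodson2} for radial data at the critical regularity. Our result is the following.

\begin{theorem}\label{main}
Let $2<p<3$ and $s<1$. Suppose that
$$s\ge s_p\ \hbox{ if }p<\tfrac52,\qquad\qquad s>s_p+\frac{2p-5}{4p}\ \hbox{ if }p\ge\tfrac52.$$
Then for every $(u_0,u_1)\in\cH^s$ there is a unique global solution of \eqref{nlw} with $u[0]=(u_0,u_1)$ such that
$$u[\cdot]\in C(\R;\cH^s),\qquad u\in L^{2/s_p}_{t,\mathrm{loc}}L^{2(p-1)}_x.$$
On each bounded time interval it depends on the data in a locally Lipschitz manner.
\end{theorem}

\begin{remark}
For $2<p<\frac52$ the global theory now matches the local theory, endpoint included. To our knowledge this was not previously known for any power in $(2,3)$. For $\frac52\le p<3$ we improve the threshold of \cite{kpv}, for instance from $\frac{29}{54}$ to $\frac13$ at $p=\frac52$, but we do \emph{not} reach $s=s_p$. The remaining gap is less than $\frac1{12}$ of a derivative.
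\end{remark}

As in \cite{bourgain} and the almost conservation method of \cite{ckstt}, we split $u=v+w$ at a large frequency $N$ and follow the energy of the low frequency part $v$, which starts out as $o(N^{2-2s})$. The usual loss in such arguments comes from iterating the local theory over many short time intervals. To avoid it we also follow the flux of $|v|^{p+1}$ through all light cones. The kernel of the wave propagator is concentrated near such cones, so a flux bound controls the interactions transmitted by the potential $|v|^{p-1}$. A flux of size $o(N^{2-2s_p})$ turns out to make this potential a small perturbation at all frequencies above $N$, on a whole unit time interval.

Pairing the flux with the fundamental solution is a classical device \cite{jorgens}, \cite{grillakis}. Tao \cite[Section 4]{tao} used it to bound the long-range part of the Duhamel integral for the quintic equation, and the Schur test in Proposition \ref{weighted} is an estimate of that type. Weighted $L^2$ estimates for waves with time-dependent potentials appear in Ruiz and Vega \cite{rv}, and Bringmann \cite{bringmann} propagated a flux together with an almost conserved energy in a random data problem. Lemma \ref{chain} adapts the standard composition estimates for powers (see \cite{rs}) to our weighted norms.

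\begin{remark}
The value $\frac52$ reflects the finite smoothness of $f$. Frequencies $M<N$ are not perturbative, and when $s=s_p$ our spacetime bound for them deteriorates like $(N/M)^b$ with $b=\frac{5-p}{2(3-p)}$. Their influence on frequency $N$ is damped by $(M/N)^p$. The condition $b<p$ is exactly $p<\frac52$.
\end{remark}

\section{Notation}\label{notation}

Higher regularity persists (Lemma \ref{local}), so it suffices to treat the following two cases. In each we fix an auxiliary exponent $b$.
\begin{itemize}
\item[(I)] $p<\frac52$, $s=s_p$, and $b=\frac{5-p}{2(3-p)}$.
\item[(II)] $p\ge\frac52$, $s_p+\frac{2p-5}{4p}<s<\frac7{12}$, and $b<p$ is sufficiently close to $p$.
\end{itemize}
In both cases
\begin{equation}\label{bcond}
1<b<p,\qquad 2(1-s)(p-1)\le(5-p)\Big(1-\frac1{2b}\Big).
\end{equation}
Indeed, the second relation is an equality in case (I), and also when $b=p$ and $s=s_p+\frac{2p-5}{4p}$. In case (I) we have $b-\frac32=\frac{p-2}{3-p}<3s$, so we may fix $0<\sigma_0<s$ with
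\begin{equation}\label{sigma}
b-\tfrac32+\sigma_0<(3-\sigma_0)(s-\sigma_0).
\end{equation}
In case (II) put $\sigma_0:=\frac14$; it will play no role. We set $\theta:=\frac{p-1}{p+1}\in(\frac13,\frac12)$. Implicit constants in $\lesssim$ depend only on these exponents and on fixed cutoff functions.

The letters $K,L,M,N$ denote dyadic numbers. Let $P_{\le M}$ be the spatial Fourier multiplier with symbol $\varphi(\xi/M)$, where $\varphi$ is a smooth radial cutoff equal to $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Put $P_{>M}:=1-P_{\le M}$ and $P_M:=P_{\le M}-P_{\le M/2}$, and abbreviate $u_{\le M}:=P_{\le M}u$, $u_{>M}:=P_{>M}u$. Spatial differences are written $\delta_yg(t,x):=g(t,x+y)-g(t,x)$.

Throughout, $N$ is a large frequency, $A:=N^{1-s}$, and $N_0<N$ is the least dyadic number with $N_0\ge N^{1-1/(2b)}$. We group the lowest frequencies into one block:
$$u_{N_0}:=P_{\le N_0}u,\qquad u_M:=P_Mu\quad(M>N_0).$$
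From $s\ge s_p$ and \eqref{bcond} respectively,
\begin{equation}\label{AN}
(A^2N)^\theta\le N,\qquad (A^2M^3)^\theta\le M^2\quad(M\ge N_0).
\end{equation}
To each $M\ge N_0$ we attach a time scale $R_M$ and three weights:
$$\begin{array}{c|cccc}
&R_M&\mu_M&e_M&\omega_M\\ \hline
M\le N&(M/N)^{2b-1}&M&AR_M^{-1/2}&N^{\frac12-s}(N/M)^b\\
M\ge N&1&N(M/N)^\theta&M^{1-s}&N^{\frac12-s}(M/N)^{1/6}
\end{array}$$
Then $R_M\ge1/M$, $R_{N_0}\sim1/N_0$, and
\begin{equation}\label{mu}
(A^2M)^\theta R_M^{1-2\theta}\lesssim\mu_M.
\end{equation}
For $M=N_0$ and $M\ge N$ this follows from \eqref{AN}, and in between the ratio of the two sides is a monomial in $M$. Since $\frac\theta2-s\le\frac16$ and $c:=\frac56-s-\frac\theta2>0$, we also have
\begin{equation}\label{omega}
M^{-1}\mu_M^{1/2}e_M\le\omega_M,\qquad \mu_M^{1/2}\omega_M=e_M\min(1,(N/M)^c).
\end{equation}

Spacetime norms are taken over $I\times\R^3$, where $I=[0,T]$ and $T\le1$. Functions on this slab are extended by zero after any derivatives have been taken. For $0\le\sigma<1$ put
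$$Y_\sigma:=L^{2/\sigma}_tL^{2/(1-\sigma)}_x,$$
and let $Y_\sigma'$ be the space with the conjugate exponents.

\section{Strichartz estimates, flux norms, and weighted estimates}

Let $m$ denote any fixed smooth function with compact support in $\R^3\setminus\{0\}$, and let $U_M(t)$ be the multiplier with symbol $e^{\pm it|\xi|}m(\xi/M)$. We use the Strichartz estimates \cite{gv}, \cite{ls}
\begin{align}
\|U_M(t)g\|_{Y_\sigma}&\lesssim M^\sigma\|g\|_{L^2},&&0\le\sigma<1,\label{str1}\\
\|\phi\|_{Y_\sigma}+\|\phi[\cdot]\|_{L^\infty_t\cH^\sigma}&\lesssim\|\phi[0]\|_{\cH^\sigma}+\|\Box\phi\|_{Y'_{1-\sigma}},&&0<\sigma<1.\label{str2}
\end{align}
(Frequencies below $1$ are handled by Bernstein's inequality, since $T\le1$.) H\"older's inequality gives
\begin{equation}\label{holder}
\|V\phi\|_{Y'_{1-\sigma}}\le\|V\|_{L^2_{t,x}}\|\phi\|_{Y_\sigma},\qquad
\big\||\phi|^{p-1}\big\|_{L^2_{t,x}}\le T^{\frac{3-p}2}\|\phi\|_{Y_{s_p}}^{p-1}.
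\end{equation}

\begin{lemma}[Local theory \cite{ls}]\label{local}
Data in $\cH^{s_p}$ give a unique solution in $C_t\cH^{s_p}\cap Y_{s_p}$, for a time depending only on their norm. If $s_p\le\sigma<1$ and the data lie in $\cH^\sigma$, then the solution lies in $C_t\cH^\sigma\cap Y_\sigma$ on any interval where it lies in $Y_{s_p}$. Solutions bounded in $Y_{s_p}$ depend on their data in a Lipschitz manner in these norms.
\end{lemma}

\begin{proof}
The first claim is a contraction argument using \eqref{str2} and \eqref{holder}. After subdividing time, the same estimates show that $\Box\phi=V\phi$ is wellposed in $C_t\cH^\sigma\cap Y_\sigma$, with bounds depending on $\|V\|_{L^2_{t,x}}$. This space embeds in $Y_{s_p}$. Apply this to $\phi=u$, and to the difference of two solutions $u,\tilde u$, for which $|V|\lesssim|u|^{p-1}+|\tilde u|^{p-1}$.
\end{proof}

We now introduce three norms. For a Borel function $h$ on $\R^{1+3}$, the \emph{flux norm} is
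$$\|h\|_\cF:=\sup_\psi\Big(A^{-2}\int_{\R^3}|h(\psi(x),x)|^{p+1}\,dx\Big)^{1/(p+1)},$$
where $\psi$ ranges over all $1$-Lipschitz functions $\R^3\to\R$. Their graphs include the time slices and the forward and backward light cones. Define also
\begin{align*}
\|g\|_\cS&:=\sup\big\{\||h|^{\frac{p-1}2}g\|_{L^2_{t,x}}:\|h\|_\cF\le1\big\},\\
\|F\|_\cN&:=\inf\big\{\|g\|_{L^2_{t,x}}:|F|\le|h|^{\frac{p-1}2}|g|\hbox{ a.e.},\ \|h\|_\cF\le1\big\}.
\end{align*}
Directly from the definitions,
\begin{equation}\label{dual}
\iint|Fg|\le\|F\|_\cN\|g\|_\cS,\qquad\big\||h|^{p-1}g\big\|_\cN\le\|h\|_\cF^{p-1}\|g\|_\cS.
\end{equation}

All three norms are monotone and translation invariant, and obey Minkowski's inequality. For $\cN$ the last property holds because the weights $V=|h|^{p-1}$ with $\|h\|_\cF\le1$ form a convex set, and
$$\sum_iV_i^{1/2}|g_i|\le\Big(\sum_i\lambda_iV_i\Big)^{1/2}\Big(\sum_i|g_i|^2/\lambda_i\Big)^{1/2},\qquad\lambda_i:=\frac{\|g_i\|_2}{\sum_j\|g_j\|_2}.$$
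The same argument applies to integrals. Thus convolution with an integrable kernel is bounded in each norm. In particular, a spatial derivative costs $O(M)$ on functions of frequency $O(M)$, and $\|P_Mg\|\lesssim M^{-1}\|\nabla P_Mg\|$. We use these facts without further mention.

\begin{proposition}[Weighted estimate]\label{weighted}
Let $M\ge N_0$ and let $J$ be a time interval of length at most $R_M$. For any measurable $a(t,t')$ with $|a|\le1$,
\begin{equation}\label{w1}
\Big\|1_J(t)\int_Ja(t,t')U_M(t-t')F(t')\,dt'\Big\|_\cS\lesssim\mu_M\|F\|_\cN.
\end{equation}
Moreover
\begin{equation}\label{w2}
\|1_J(t)U_M(t)g\|_\cS\lesssim\mu_M^{1/2}\|g\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the operator in \eqref{w1}. By adding the two weights that occur, it suffices to prove
$$\|\Phi^{\theta/2}\mathcal T\Phi^{\theta/2}\|_{L^2\to L^2}\lesssim\mu_M$$
for $\Phi=|h|^{p+1}$ with $\|h\|_\cF\le1$. We may assume $h$ is bounded. Write $\mathcal T=\sum_\rho\mathcal T_\rho$ over dyadic $1/M\le\rho\lesssim R_M$. Here $\mathcal T_\rho$ is the part with $\rho/2<|t-t'|\le\rho$, except that $\mathcal T_{1/M}$ contains all $|t-t'|\le1/M$. Since $U_M(t)$ is bounded on $L^2_x$,
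$$\|\mathcal T_\rho\|_{L^2\to L^2}\lesssim\rho.$$

By stationary phase, the kernel of $U_M(t)$ is
$$O\big(M^3(1+M|t|)^{-1}(1+M||x|-|t||)^{-2}\big).$$
Substituting $t'=t\pm|x-x'|+\tau$ and using the flux bound on the resulting cones, we get for every $(t,x)$
$$\iint\frac{M^2\rho^{-1}\,\Phi(t',x')}{(1+M||x-x'|-|t-t'||)^2}\,dx'dt'\lesssim\frac{M^2A^2}\rho\int_\R\frac{d\tau}{(1+M|\tau|)^2}\lesssim\frac{A^2M}\rho.$$
Schur's test gives $\|\Phi^{1/2}\mathcal T_\rho\Phi^{1/2}\|_{L^2\to L^2}\lesssim A^2M/\rho$. Stein's interpolation theorem, applied to $\Phi^{z/2}\mathcal T_\rho\Phi^{z/2}$, then gives
$$\|\Phi^{\theta/2}\mathcal T_\rho\Phi^{\theta/2}\|_{L^2\to L^2}\lesssim(A^2M)^\theta\rho^{1-2\theta}.$$
As $\theta<\frac12$, we can sum in $\rho$, and \eqref{mu} yields \eqref{w1}. Finally \eqref{w2} follows by $TT^*$ from the case $a=1$, with $|m|^2$ in place of $m$.
\end{proof}

We combine the weighted and Strichartz norms into
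$$\|g\|_{X_M}:=\mu_M^{-1/2}\|g\|_\cS+\sum_{\sigma\in\{0,\theta,s,1-\sigma_0\}}M^{-\sigma}\|g\|_{Y_\sigma}.$$

\begin{corollary}\label{linear}
Let $M>N_0$. Suppose that $\phi$ has spatial frequencies in $M/2\le|\xi|\le2M$ and that $\Box\phi=P_MF+P_MG$ on $I$. Then
$$\|\nabla_{t,x}\phi\|_{X_M}\lesssim D+\mu_M^{1/2}\|P_MF\|_\cN+M^{1-s}\|G\|_{Y'_{1-s}},$$
where $D=\|\nabla_{t,x}\phi(0)\|_{L^2}$ if $M>N$, and $D=R_M^{-1/2}\|\nabla_{t,x}\phi\|_{L^\infty_tL^2_x}$ if $M\le N$.
\end{corollary}

\begin{proof}
Fix a weight in the definition of $\cS$ and a factorisation of $P_MF$ in the definition of $\cN$. Then every norm on the left has time exponent at least $2$, and both forcing norms have time exponent at most $2$.

Divide $I$ into $O(1/R_M)$ intervals of length at most $R_M$, using a single interval if $M>N$. On each one, Duhamel's formula expresses $\nabla_{t,x}\phi$ through operators of the form $U_M$. The free part is controlled by \eqref{str1} and \eqref{w2}. The contribution of $P_MF$ to the $\cS$ norm is controlled by \eqref{w1}.

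For each other pair of norms, compose one of \eqref{str1}, \eqref{w2} with the dual of one of them. The input time exponent is then strictly smaller than the output time exponent. Under this condition the Christ--Kiselev lemma \cite{ck} shows that the bound survives restriction to $t'<t$. Now square-sum over the intervals.
\end{proof}

\section{Spacetime bounds from a flux bound}\label{spacetime}

In this section $u$ is a solution with data in $\cH^1$. Since $f:H^1\to L^2$ is locally Lipschitz, $u$ is global and $f(u)\in C_tL^2_x$. Hence $u\in Y_\sigma$ for $0\le\sigma<1$, and $u_{\le M}\in C^2_tH^k_x$ for every $k$. Put
$$v:=u_{\le N},\qquad w:=u_{>N},\qquad W:=\|w\|_{Y_s}+\|w[\cdot]\|_{L^\infty_t\cH^s}.$$

Let $\eta>0$ be a small constant, depending only on the exponents, and let $\kappa:=\eta^{(p+1)/2}$. Implicit constants do not depend on $\eta$. We assume that the data satisfy
\begin{equation}\label{data}
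\begin{gathered}
\|P_{>N/2}u[0]\|_{\cH^s}\le\kappa,\qquad\|\nabla_{t,x}v(0)\|_{L^2}\le\eta\kappa A,\\
N^{\frac{3\theta}2-s}\|u[0]\|_{\cH^s}\le\eta^2A^{\frac2{p+1}}.
\end{gathered}
\end{equation}
Note that $\frac{3\theta}2=3(\frac12-\frac1{p+1})>s$ in both cases (I) and (II). We also make the \emph{bootstrap hypothesis} that on $I$
\begin{equation}\label{boot}
\|v\|_\cF^{p+1}+A^{-2}\|\nabla_{t,x}v\|_{L^\infty_tL^2_x}^2\le\kappa^2,\qquad W\le\eta.
\end{equation}
In particular $\|u_{\le M}\|_\cF\lesssim\eta$ for $M\le N$. Interpolation between $Y_0$ and $Y_s$ gives
\begin{equation}\label{tail}
\|u_{>L}\|_{Y_\sigma}\lesssim WL^{\sigma-s}\qquad(L\ge N,\ 0\le\sigma\le s).
\end{equation}

We first check that time derivatives cost no more than spatial ones in the flux norm.

\begin{lemma}[Flux of derivatives]\label{dt}
For $N_0\le M\le N$ we have $\|\nabla_{t,x}u_{\le M}\|_\cF\lesssim\eta M$.
\end{lemma}

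\begin{proof}
Only the time derivative needs an argument. Let $U:=u_{\le M}$. Taylor's formula on $[t-1/M,t]$, or on $[0,t]$ if $t<1/M$, gives
$$|\partial_tU(t)|\lesssim|\partial_tU(0)|+M|U(t)|+M|U(t-1/M)|+\int_{t-1/M}^t|\partial_t^2U|.$$
The first term has flux norm $O(\eta M)$ by Bernstein's inequality and \eqref{data}. The same holds for the next two terms, and for the contribution of $\Delta U$ to $\partial_t^2U=\Delta U-P_{\le M}f(u)$. It remains to prove
$$\|\mathcal K*|v|^p\|_\cF+\|\mathcal K*|w|^p\|_\cF\lesssim\eta M^2,\qquad\mathcal K(t,x):=\frac{M^41_{[0,1/M]}(t)}{(1+M|x|)^4}.$$

The function $\mathcal K*|v|^{p+1}$ is $O(M^3A^2)$ by the bound on time slices, and its integral over any graph is $O(\eta^{p+1}A^2)$. Since $(\mathcal K*|v|^p)^{p+1}\lesssim(\mathcal K*|v|^{p+1})^p$, we obtain from \eqref{AN}
$$\|\mathcal K*|v|^p\|_\cF\lesssim\eta(A^2M^3)^\theta\le\eta M^2.$$

By \eqref{tail} with $\sigma=\frac{p-2}p$, the norm of $|w|^p$ in $L^{2/(p-2)}_tL^1_x$ is $O(\beta)$, where $\beta:=\eta N^{p-2-ps}$. So $\mathcal K*|w|^p$ is $O(M^{(p+4)/2}\beta)$, and its integral over any graph is $O(M\beta)$. Therefore
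$$\big(M^{-2}\|\mathcal K*|w|^p\|_\cF\big)^{p+1}\lesssim A^{-2}M^{\frac{p^2}2-1}\beta^{p+1}\le\eta^{p+1}N^{\frac{p^2}2-1-p-(s-s_p)(p^2+p-2)}.$$
The last exponent is negative in case (I). In case (II) we have $(s-s_p)(p^2+p-2)\ge p(2p-5)/4$, so it is at most $\frac p4-1<0$.
\end{proof}

Our goal is to bound
$$B:=W+\sup_{M\ge N_0}e_M^{-1}\|\nabla_{t,x}u_M\|_{X_M}.$$
The lowest block can be handled at once. By Bernstein's inequality, the bound on time slices for the weight, and \eqref{AN},
$$\|\nabla_{t,x}u_{N_0}\|_{Y_\sigma}\lesssim N_0^{3\sigma/2}\kappa A,\qquad\|\nabla_{t,x}u_{N_0}\|_\cS\lesssim(A^2N_0^3)^{\theta/2}\kappa A\le N_0\kappa A.$$
Since $e_{N_0}\sim AN_0^{1/2}$, this gives
\begin{equation}\label{block}
\|\nabla_{t,x}u_{N_0}\|_{X_{N_0}}\lesssim\kappa e_{N_0}.
\end{equation}
Corollary \ref{linear} with $F=0$ and $G=f(u)$ now shows that $B$ is finite. By \eqref{omega},
\begin{equation}\label{Sbound}
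M^{-1}\|\nabla_{t,x}u_M\|_\cS\le B\omega_M\quad(M\ge N_0),\qquad\|u_M\|_\cS\lesssim B\omega_M\quad(M>N_0).
\end{equation}

The next lemma is where the inequality $b<p$ is used.

\begin{lemma}[High frequencies generated by low ones]\label{chain}
If $N_0\le M\le N$ and $L\ge M$, then
$$\|P_L\nabla_{t,x}f(u_{\le M})\|_\cN\lesssim\eta^{p-1}B\,(M/L)^{p-1}M\omega_M.$$
\end{lemma}

\begin{proof}
Let $U:=u_{\le M}$. For $k>0$ define
$$D_k:=\sum_{N_0\le K\le M}(K/M)^k\sum_{i=0}^2K^{-i-1}|\nabla^i\nabla_{t,x}u_K|.$$
Then $|\nabla^i\nabla_{t,x}U|\le M^{i+1}D_{i+1}$ for $i=0,1,2$. Lemma \ref{dt} gives $\|D_k\|_\cF\lesssim\eta$ for each fixed $k>0$, and \eqref{Sbound} gives $\|D_k\|_\cS\lesssim B\omega_M$ for each fixed $k>b$.

Fix $\varepsilon>0$ so small that $k:=p-(p-1)\varepsilon>b$ and $\varepsilon<3-p$. Put $H:=|U|+D_\varepsilon$ and $Z:=D_k$. At each point, $D_k$ is nonincreasing and log-convex in $k$. Hence
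$$D_1\le H^{1-1/p}Z^{1/p},\qquad D_2\le H^{1/p}Z^{1-1/p},\qquad D_3\le Z.$$
For $y\in\R^3$ let
$$H_y(x):=H(x)+H(x+y)+\int_0^1H(x+\tau y)\,d\tau,$$
and define $Z_y$ in the same way. Then $\|H_y\|_\cF\lesssim\eta$ and $\|Z_y\|_\cS\lesssim B\omega_M$.

If $\partial$ is any spacetime derivative, then
$$\nabla\partial f(U)=f'(U)\nabla\partial U+f''(U)\nabla U\,\partial U.$$
Apply $\delta_y$. When the difference falls on $f''(U)$, use that $f''$ is H\"older continuous of order $p-2$. This term is
$$\lesssim M^2(M|y|)^{p-2}\big(H_y^{1-1/p}Z_y^{1/p}\big)^p.$$
In the other terms use the fundamental theorem of calculus along the segment from $x$ to $x+y$. They are bounded by $M^3|y|$ times products of the types $H^{p-1}D_3$ and $H^{p-2}D_1D_2$, where each factor is evaluated at an endpoint of the segment or averaged over it. Using H\"older's inequality for the averages, we conclude that
$$|\delta_y\nabla\partial f(U)|\lesssim M^2\big((M|y|)^{p-2}+M|y|\big)H_y^{p-1}Z_y.$$

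Finally, $P_Lg=L^{-1}\int L^3q(Ly)\cdot\delta_y\nabla g\,dy$ for a fixed Schwartz vector field $q$ of mean zero. The claim follows from \eqref{dual}.
\end{proof}

We split the nonlinearity as $f(u)=F+G$, where
\begin{equation}\label{FG}
F:=f(v)+f'(v)w,\qquad|G|\lesssim|v|^{p-2}w^2+|w|^p.
\end{equation}
For $L\ge N$ put $\Gamma_L:=|v|^{p-2}|u_{>L}|+|u_{>L}|^{p-1}$, so that $|G|\lesssim\Gamma_N|w|$.

\begin{lemma}[Bounds on the nonlinearity]\label{nonlin}
For $M>N_0$ and $L\ge N$,
$$\|P_MF\|_\cN\lesssim\eta^{p-1}B\omega_M,\qquad\|\Gamma_L\|_{L^2_{t,x}}\lesssim\eta^{p-2}B,\qquad\|G\|_{Y'_{1-s}}\lesssim\eta^{p-1}B.$$
\end{lemma}

\begin{proof}
Consider $P_Mf(v)$. For $M\ge N$ the bound follows from Lemma \ref{chain}, because $\omega_N\le\omega_M$. For $M<N$ that lemma handles $P_Mf(u_{\le M})$, while \eqref{dual} and \eqref{Sbound} give
$$\|f(v)-f(u_{\le M})\|_\cN\lesssim\eta^{p-1}B\sum_{M<K\le N}\omega_K\lesssim\eta^{p-1}B\omega_M.$$

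Next consider $P_M(f'(v)u_K)$ for $K>N$. Its $\cN$ norm is always $O(\eta^{p-1}B\omega_K)$. Let $M':=\max(M,N)$. If $K\ge32M'$, we may replace $f'(v)$ by $P_{>K/16}f'(v)$, which is an average of differences $\delta_yf'(v)$ at scale $|y|\sim1/K$. In the notation of the previous proof, with $U=v$, we have $|\delta_yf'(v)|\lesssim N|y|H_y^{p-1}$. So for these $K$ we gain a factor $N/K$. The first claim follows, since
$$\sum_{N<K<32M'}\omega_K+\sum_{K\ge32M'}\frac NK\omega_K\lesssim\omega_{M'}\le\omega_M.$$

For $K>N$, H\"older's inequality and the definition of $B$ give
\begin{align*}
\big\||v|^{p-2}u_K\big\|_{L^2_{t,x}}&\le\big\||v|^{\frac{p-1}2}u_K\big\|_{L^2_{t,x}}^{2s_p}\|u_K\|_{L^2_{t,x}}^{1-2s_p}\\
&\lesssim\eta^{p-2}B\mu_K^{s_p}K^{-s}\le\eta^{p-2}B(N/K)^{(1-\theta)s_p},
\end{align*}
which is summable in $K$. Also $\||u_{>L}|^{p-1}\|_{L^2_{t,x}}\lesssim W^{p-1}\le\eta^{p-2}B$ by \eqref{holder} and \eqref{tail}. This proves the second claim. The third follows from the second, \eqref{holder}, and $W\le\eta$.
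\end{proof}

\begin{proposition}[Spacetime bounds]\label{Bsmall}
If $\eta$ is small enough, then \eqref{data} and \eqref{boot} imply $B\lesssim\kappa$.
\end{proposition}

\begin{proof}
Apply Corollary \ref{linear} to $u_M$ for $M>N_0$. By \eqref{data} and \eqref{boot} we have $D\lesssim\kappa e_M$. Since $M^{1-s}\le e_M$, Lemma \ref{nonlin} and \eqref{omega} give
$$\|\nabla_{t,x}u_M\|_{X_M}\lesssim(\kappa+\eta^{p-1}B)e_M.$$
The same bound holds for $M=N_0$ by \eqref{block}.

Next write $w=\phi+\sum_{M>N}\phi_M$, where $\Box\phi=P_{>N}G$ with $\phi[0]=w[0]$, and $\Box\phi_M=P_MF$ with zero data. By \eqref{str2}, $\phi$ contributes $O(\kappa+\eta^{p-1}B)$ to $W$. By Corollary \ref{linear} and \eqref{omega}, the contribution of $\phi_M$ is
$$\lesssim M^{s-1}\|\nabla_{t,x}\phi_M\|_{X_M}\lesssim\eta^{p-1}B(N/M)^c,$$
which is summable. Thus $B\lesssim\kappa+\eta^{p-1}B$. Since $B$ is finite, the claim follows.
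\end{proof}

\section{Proof of main theorem}

We now recover the flux hypothesis with a better constant.

\begin{proposition}[Almost conservation of energy and flux]\label{flux}
If $\eta$ is small enough, then \eqref{data} and \eqref{boot} imply
$$\|v\|_\cF^{p+1}+A^{-2}\|\nabla_{t,x}v\|_{L^\infty_tL^2_x}^2\lesssim\eta^{1/2}\kappa^2.$$
\end{proposition}

Let us first deduce Theorem \ref{main}. Fix $\eta$ small. Given $(u_0,u_1)\in\cH^s$, consider the regularised data $P_{\le K}(u_0,u_1)\in\cH^1$ for $K\ge1$. They all satisfy \eqref{data} for one sufficiently large $N$. The first two conditions follow from dominated convergence on the Fourier side, using $s<1$. The third holds because
$$\frac{2(1-s)}{p+1}+s-\frac{3\theta}2\ge\frac{3-p}{2(p+1)}>0.$$

Let $u$ be the solution with one of these regularised data. By \eqref{data} and Bernstein's inequality,
\begin{equation}\label{E0}
E(v[0])\lesssim\eta^2\kappa^2A^2,
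\end{equation}
and \eqref{boot} holds strictly when $T=0$. The quantities in \eqref{boot} are continuous in $T$. For the flux norm, this is because one may restrict to $\psi$ with values in $[0,T]$, and $\partial_tv\in C_tL^{p+1}_x$. Propositions \ref{Bsmall} and \ref{flux} improve both inequalities in \eqref{boot} by a factor of two. Hence \eqref{boot} holds with $T=1$.

As $N$ is fixed, the regularised solutions are therefore bounded in $L^\infty([0,1];\cH^s)$, uniformly in $K$. By the local theory they are bounded in $Y_{s_p}$. By Lemma \ref{local} they converge in $C([0,1];\cH^s)\cap Y_s$ to a solution with data $(u_0,u_1)$. Since the data were arbitrary, we may repeat this on successive unit intervals and reverse time. Uniqueness, Lipschitz dependence, and the larger values of $s$ follow from Lemma \ref{local}.

It remains to prove Proposition \ref{flux}.

\begin{proof}[Proof of Proposition \ref{flux}]
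We use $B\lesssim\kappa$ throughout and write $P:=P_{\le N}$. The energy density $\mathbf e$ of $v$ satisfies
$$\partial_t\mathbf e-\nabla\cdot(\partial_tv\,\nabla v)=\partial_tv\,(f(v)-Pf(u)).$$
Let $\psi:\R^3\to I$ be $1$-Lipschitz. Integrating over $0<t<\psi(x)$ produces, on the graph of $\psi$, the boundary density
$$\mathbf e+\partial_tv\,\nabla v\cdot\nabla\psi\ge\frac{|v|^{p+1}}{p+1}.$$

We average this identity over translates of $\psi$. Fix a Schwartz function $\zeta\ge0$ with integral $1$, with $\zeta(0)>0$, and with Fourier support in the unit ball. Let $\zeta_N:=N^3\zeta(N\cdot)$ and
$$\chi(t,x):=\int\zeta_N(y)1_{t<\psi(x-y)}\,dy.$$
Bernstein's inequality applied to $y\mapsto\zeta_N(y)v(t,x+y)$, followed by Jensen's inequality, gives
$$|v(t,x)|^{p+1}\lesssim\int\zeta_N(y)|v(t,x+y)|^{p+1}\,dy.$$
Consequently
$$\int|v(\psi(x),x)|^{p+1}\,dx\lesssim E(v[0])+|Q|,\qquad Q:=\iint\chi\,\partial_tv\,(Pf(u)-f(v)).$$
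For constant $\psi$ the same right side bounds the whole energy at time $\psi$. In view of \eqref{E0}, it suffices to show that
\begin{equation}\label{target}
|Q|\lesssim\eta^{1/2}\kappa^2A^2
\end{equation}
uniformly in $\psi$. With $z:=P_{>N}(\chi\partial_tv)$, the splitting \eqref{FG} gives
$$Q=-\iint zF+\iint\chi\,\partial_t(f(v))\,w+\iint P(\chi\partial_tv)\,G=:Q_1+Q_2+Q_3.$$

\emph{The cutoff.} We have both
$$|\delta_y\chi|\lesssim N|y|\qquad\hbox{and}\qquad|\delta_y\chi(t,x)|\le\int\zeta_N(y')1_{|t-\psi(x-y')|\le|y|}\,dy'.$$
Each region $|t-\psi(x-y')|\le|y|$ is foliated by $1$-Lipschitz graphs. H\"older's inequality on these graphs gives, for $\|h\|_\cF\le1$,
$$\iint|h|^{p-1}|\delta_y\chi|^2|\partial_tv|^2\lesssim N|y|^2A^2\|\partial_tv\|_\cF^2.$$
By Lemma \ref{dt}, then,
\begin{equation}\label{layer}
\|(\delta_y\chi)\partial_tv\|_\cS\lesssim\eta N^{3/2}A|y|.
\end{equation}
The commutator of $\chi$ with a spatial convolution, applied to a function $g$, is an average of translates of $(\delta_y\chi)g$. We use this twice below.

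\emph{The term $Q_1$.} Since $P_{>N}v=P_{>N}u_N$,
$$z=\chi P_{>N}\partial_tu_N+[\chi,P]\partial_tv.$$
Thus $\|z\|_\cS\lesssim\eta N^{1/2}A$ by \eqref{Sbound} and \eqref{layer}. The frequencies of $z$ lie in $N\le|\xi|\le3N$, so we may replace $F$ by $(P_N+P_{2N}+P_{4N})F$. Since $\omega_N=N^{-1/2}A$, Lemma \ref{nonlin} and \eqref{dual} give
$$|Q_1|\lesssim\eta^p\kappa A^2.$$

\emph{The term $Q_2$.} Let $g:=\partial_t(f(v))=f'(v)\partial_tv$. For $L>N$ let $\tilde P_L:=P_{L/2}+P_L+P_{2L}$, and write $\tilde P_L(\chi g)=\chi\tilde P_Lg+[\tilde P_L,\chi]g$. Estimate the first term by Lemma \ref{chain}, and the second by \eqref{dual} and \eqref{layer}. This gives
$$\|\tilde P_L(\chi g)\|_\cN\lesssim\eta^p\frac NLN^{1/2}A.$$
Pairing with $u_L$ and using \eqref{Sbound},
$$|Q_2|\lesssim\eta^p\kappa N^{1/2}A\sum_{L>N}\frac NL\omega_L\lesssim\eta^p\kappa A^2.$$
As $\eta^p\kappa=\eta^{(p-1)/2}\kappa^2$, both $Q_1$ and $Q_2$ obey \eqref{target}.

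\emph{The term $Q_3$.} For $N_0\le M\le N$, let $h_M$ be the convolution of $|\partial_tu_M|$ with the absolute value of the kernel of $P$. Then $|P(\chi\partial_tv)|\le\sum_Mh_M$, and
\begin{equation}\label{h}
\|h_M\|_\cF\lesssim\eta M,\qquad\|h_M\|_{Y_{1-\sigma_0}}\lesssim\kappa M^{1-\sigma_0}e_M.
\end{equation}

For $K>N$ we have $\|u_K\|_\cS\lesssim\kappa\mu_K^{1/2}K^{-s}$, and $\|u_K\|_{L^{p+1}_{t,x}}\le\|u_K\|_{Y_\theta}\lesssim\kappa K^{\theta-s}$. The function $(h_M|v|^{p-2})^{1/(p-1)}$ has flux norm $O(\eta M^{1/(p-1)})$. Hence
\begin{equation}\label{a1}
\iint h_M|v|^{p-2}u_K^2\lesssim\eta^{p-1}M\|u_K\|_\cS^2\lesssim\eta\kappa^2A^2\,\frac MN\Big(\frac KN\Big)^{\theta-2s}.
\end{equation}
By H\"older's inequality and $s\ge s_p$, we also have
\begin{equation}\label{a2}
\begin{split}
\iint h_M|u_K|^p&\le\Big(\iint h_M^{p-1}u_K^2\Big)^{1-s_p}\Big(\iint|u_K|^{p+1}\Big)^{s_p}\\
&\lesssim\eta M\kappa^p\mu_K^{1-s_p}K^{p-2-ps}\lesssim\eta\kappa^2A^2\,\frac MN\Big(\frac KN\Big)^{\frac1{p+1}-s_p}.
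\end{split}
\end{equation}

In case (II) both powers of $K/N$ are negative. We sum in $K$ by the triangle inequality in the weighted $L^2$ and $L^p$ spaces, and then sum in $M$. By \eqref{FG} this gives $|Q_3|\lesssim\eta\kappa^2A^2$.

In case (I) both powers of $K/N$ are at most $\frac13$. Given $M$, put $n:=N/M$ and choose a dyadic $L\ge N$ with $L/N\sim n^{3-\sigma_0}$. Let $w':=\sum_{N<K\le L}u_K$. Then
$$|G|\lesssim|v|^{p-2}|w'|^2+|w'|^p+\Gamma_L|u_{>L}|.$$
By \eqref{a1} and \eqref{a2}, the contribution of the first two terms to $\iint h_M|G|$ is
$$\lesssim\eta\kappa^2A^2n^{-1}(L/N)^{1/3}\lesssim\eta\kappa^2A^2n^{-\sigma_0/3}.$$
By Lemma \ref{nonlin}, \eqref{h}, and \eqref{tail}, the contribution of the last term is at most
$$\|\Gamma_L\|_{L^2_{t,x}}\|h_M\|_{Y_{1-\sigma_0}}\|u_{>L}\|_{Y_{\sigma_0}}\lesssim\kappa^3A^2\,n^{b-\frac32+\sigma_0-(3-\sigma_0)(s-\sigma_0)}.$$
This power of $n$ is negative by \eqref{sigma}. Summing in $M$ again gives $|Q_3|\lesssim\eta\kappa^2A^2$. This establishes \eqref{target}, and with it Proposition \ref{flux} and Theorem \ref{main}.
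\end{proof}

\end{document}
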